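\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qu}[thm]{Question}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\Per}{\mathcal{P}}
\newcommand{\wM}{\widetilde{M}}
\newcommand{\wPSL}{\widetilde{\mathit{PSL}}(2,\mathbb{R})}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\CR}{cr}

\title[Smooth taut foliations]{Contact structures, Anosov flows and smooth taut foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that there are infinitely many closed hyperbolic $3$-manifolds that admit taut foliations, even of class $C^{1+\theta}$ for all $\theta<1$, but on which every foliation of class $C^2$ has a Reeb component. The examples are integral surgeries on the figure-eight knot. In particular, the L-space conjecture fails if foliations are required to be smooth. The proof recognises a smooth taut foliation from its contact perturbation and then applies a rigidity theorem for Anosov foliations. We also show that the fundamental groups of these manifolds have only one action on the line without global fixed points up to semi-conjugacy, and no non-trivial orientation preserving action of class $C^2$.
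\end{abstract}

\maketitle

\section{Introduction}
The approximation theorem of Eliashberg and Thurston \cite{ETh} converts a taut foliation of class $C^2$ into tight contact structures, and it is the main route by which foliations enter Floer theory. Its regularity hypothesis is often not met in practice. Gabai's construction \cite{Gab} yields smooth taut foliations on all closed oriented hyperbolic $3$-manifolds with positive first Betti number. On rational homology spheres, however, taut foliations usually come from branched surfaces, as in the work of Roberts \cite{Rob}, or from Anosov flows, and these have little transverse regularity. The leaves can always be made smooth by Calegari \cite{Cal0}, and Bowden \cite{Bow2} and Kazez and Roberts \cite{KR} have extended the approximation theorem to foliations whose tangent plane field is merely continuous (see \cite{Mas} for a recent survey). These results leave open whether any manifolds are lost by insisting on smooth foliations.

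Individual foliations that cannot be smoothed have been known since Denjoy. It is much harder to rule out \emph{all} smooth taut foliations on a manifold that has a continuous one, because the usual obstructions do not depend on regularity. Brittenham, Naimi and Roberts \cite{BNR} found graph manifolds that admit $C^0$-foliations without compact leaves, although every $C^2$-foliation on them has a compact leaf. Their argument relies on the incompressible tori in these manifolds, and to our knowledge the hyperbolic case has remained open.

\begin{qu}\label{main_qu}
Does every closed hyperbolic $3$-manifold that admits a taut foliation also admit one that is smooth, or at least of class $C^2$?
\end{qu}

We show that the answer is no. Let $M_n$ be the oriented manifold obtained by $(-n)$-surgery on the figure-eight knot. It is hyperbolic for $n\geq 5$ by Thurston \cite{Thu}, and $H_1(M_n)=\Z/n\Z$.

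\begin{thmx}\label{thmA}
Let $n\geq 5$. Then $M_n$ admits a cooriented taut foliation that is of class $C^{1+\theta}$ for all $\theta<1$, but every coorientable $C^2$-foliation on $M_n$ has a Reeb component. If $n$ is odd, then every $C^2$-foliation on $M_n$ has a Reeb component.
\end{thmx}

\noindent The existence statement is known: one takes the weak stable foliation of a volume preserving Anosov flow. We include it because it shows that the exponent $2$ is sharp. The L-space conjecture \cite{BGW}, \cite{Juh} predicts that an irreducible rational homology sphere has a cooriented taut foliation if and only if its fundamental group is left-orderable, if and only if it is not an L-space. The manifolds $M_n$ have all three properties, so Theorem \ref{thmA} shows that the conjecture is false for foliations of class $C^2$.

The strategy of the proof is taken from Bowden \cite{Bow}, where it serves to distinguish path components of spaces of taut foliations on Seifert manifolds. That paper has two ingredients. The first is to study a foliation through the isotopy class of its contact perturbation, which is controlled by classification results. The second is to promote a semi-conjugacy with an Anosov foliation to a smooth conjugacy with an algebraic model. We apply both on manifolds where the classification leaves only one possible contact structure and where no algebraic model exists.

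More precisely, Conway and Min \cite{CM} showed that $M_n$ has a unique positive universally tight contact structure, and by results of Fenley \cite{Fen} and Marty \cite{Mar} this structure has an Anosov Reeb flow. On the other hand Zung \cite{Zun} perturbs any taut $C^2$-foliation $\F$ on $M_n$ to a contact structure with a Reeb flow transverse to $\F$. Comparing the two Reeb flows by means of contact homology, as Barthelm\'e, Bowden and Mann \cite{BaM} do for two Anosov Reeb flows, we find that every closed Anosov orbit is freely homotopic to a closed transversal of $\F$. We deduce that the leaf space of $\F$ can branch in at most one direction.

The next step is to identify this leaf space. The weak stable foliation of the Anosov flow lifts to a foliation of the universal cover whose leaf space is a line, and we let $\rho_0$ denote the action of $\pi_1(M_n)$ on it. We call an action $\rho$ on $\R$ \emph{semi-conjugate} to $\rho_0$ if $h\circ\rho(\gamma)=\rho_0(\gamma)\circ h$ for all $\gamma$, where $h\colon\R\to\R$ is a continuous surjection that is non-decreasing or non-increasing.

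\begin{thmx}\label{thmB}
Let $n\geq5$. Every action of $\pi_1(M_n)$ on $\R$ by orientation preserving homeomorphisms without a global fixed point is semi-conjugate to $\rho_0$.
\end{thmx}

\noindent Bowden and Mann \cite{BoM} proved that actions such as $\rho_0$ are rigid under deformation, and Yu \cite{Yu} proved that $M_n$ has only one Anosov flow up to orbit equivalence. Theorem \ref{thmB} applies to all actions on the line, whether or not they are deformations of $\rho_0$ or come from a flow. Its proof also covers leaf spaces that branch in one direction.

The last step is a version of the rigidity theorem of Ghys \cite{Ghy}. We follow his method, with cross-ratios in place of Schwarzian derivatives, so that two derivatives and a semi-conjugacy suffice. Skew Anosov flows are defined in Section \ref{sec_Anosov}.

\begin{thmx}\label{thmC}
Let $\rho_0$ be the action on the stable leaf space of a skew Anosov flow on a closed $3$-manifold $M$. If some action of $\pi_1(M)$ on $\R$ by $C^2$-diffeomorphisms is semi-conjugate to $\rho_0$, then $\pi_1(M)$ is isomorphic to a cocompact lattice in $\wPSL$. In particular, $M$ is not hyperbolic.
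\end{thmx}

\noindent Together Theorems \ref{thmB} and \ref{thmC} imply that the left-orderable groups $\pi_1(M_n)$ admit no non-trivial homomorphism to $\mathrm{Diff}^2_+(\R)$ (Corollary \ref{no_action}).

\subsection*{Outline of paper:} Section \ref{sec_background} collects the facts about leaf spaces and Reeb flows that we need, and Section \ref{sec_Anosov} describes the manifolds $M_n$ and their Anosov flows. In Section \ref{sec_perturb} we use contact perturbations to restrict the branching of a taut $C^2$-foliation. Theorem \ref{thmB} is proved in Section \ref{sec_line} and Theorem \ref{thmC} in Section \ref{sec_rigid}. These results are combined in Section \ref{sec_final} to prove Theorem \ref{thmA}.

\subsection*{Conventions:} Throughout, $M$ is a closed, connected, oriented $3$-manifold with a Riemannian metric, and $\Gamma=\pi_1(M)$ acts on the universal cover $\wM$ by deck transformations. A foliation is of class $C^r$ if it has a foliated atlas of class $C^r$. Foliations are cooriented and actions on $1$-manifolds preserve the orientation unless we say otherwise.

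\section{Foliations and contact structures}\label{sec_background}
This section fixes notation and states the general results that we quote. The material on foliations can be found in Calegari's book \cite{Cal}.

\subsection{Leaf spaces:}\label{leaf_spaces} Assume that $M$ is hyperbolic. A foliation $\F$ on $M$ is \emph{taut} if each leaf meets a closed transversal. As $M$ is atoroidal, this is equivalent to the absence of Reeb components. By Novikov's Theorem the closed transversals of a taut foliation are non-contractible, and the leaves of the lifted foliation on $\wM$ are properly embedded planes. The space $\Lambda$ of these leaves is an oriented simply connected $1$-manifold, which need not be Hausdorff.

Each $L\in\Lambda$ divides $\wM$ into an open \emph{positive half-space} $L^+$ and an open \emph{negative half-space} $L^-$. A positive transversal can leave a negative half-space but cannot enter one. We write $L<L'$ if a positive transversal runs from $L$ to $L'$. This is a $\Gamma$-invariant partial order, and $L<L'$ implies $L'\subset L^+$ and $L^-\subset L'^-$. We will use the following standard facts.
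\begin{itemize}
\item[(F1)] If $L\neq L'$, then exactly one of the four sets $L^{\pm}\cap L'^{\pm}$ is empty.
\item[(F2)] For all $L,L'\in\Lambda$ there is some $\gamma\in\Gamma$ with $L<\gamma L'$.
\item[(F3)] There is an $\epsilon_0>0$ such that incomparable leaves have distance at least $\epsilon_0$.
\end{itemize}
Here (F2) expresses tautness, and in (F3) one takes a Lebesgue number of a cover of $M$ by foliation charts.

We say that $\F$ \emph{branches upwards} if there are leaves $L_1\neq L_2$ and a leaf $L_0$ below both, such that the intervals $[L_0,L_1)$ and $[L_0,L_2)$ of $\Lambda$ coincide. In this case
\begin{equation}\label{branch}
\overline{L_1^+}\subset L_2^- \quad\text{and}\quad \overline{L_2^+}\subset L_1^-.
\end{equation}
Downward branching is defined by reversing the coorientation. If $\F$ does not branch upwards, then two positive transversals starting on the same leaf trace out nested intervals in $\Lambda$. Since any two leaves are joined by a finite chain of comparable ones, $\Lambda$ then has the following property:
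\begin{itemize}
\item[(R)] the points above or equal to a given point form a ray, and any two points have a common upper bound.
\end{itemize}

\subsection{Reeb flows:} A contact form $\alpha$ is \emph{positive} if $\alpha\wedge d\alpha>0$, and it is \emph{hypertight} if its Reeb flow has no contractible closed orbit. The kernel of a hypertight form is universally tight by Hofer \cite{Hof}. We use the following version of the Eliashberg--Thurston theorem.

\begin{thm}[Zung \cite{Zun}]\label{Zung}
Let $\F$ be a cooriented $C^2$-foliation on $M$ without a holonomy invariant transverse measure. Then $T\F$ can be perturbed to a positive contact structure that has a contact form whose Reeb flow is transverse to $\F$.
\end{thm}

\noindent Transversality of the Reeb flow is a $C^1$-open condition on the form, so the form can be taken to be smooth and non-degenerate.

The cylindrical contact homology of a non-degenerate hypertight form is the homology of a complex generated by the good closed Reeb orbits. It splits according to free homotopy classes, and each summand depends only on the cooriented contact structure (Bao--Honda \cite{BH}, Hutchings--Nelson \cite{HN}). An Anosov Reeb flow is non-degenerate and hypertight. If its invariant bundles are orientable, then all closed orbits are positive hyperbolic, so they are good and have the same parity, and the differential vanishes. Together with Gray's Stability Theorem this gives the following known consequence.

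\begin{thm}[cf.\ the appendix of \cite{BaM}]\label{homology}
Let $\alpha_0$ be a contact form whose Reeb flow is Anosov with orientable invariant bundles. Let $\alpha$ be a non-degenerate hypertight form that defines an isotopic cooriented contact structure. Then every free homotopy class that contains a closed Reeb orbit of $\alpha_0$ contains one of $\alpha$.
\end{thm}

\noindent Here closed orbits may be multiply covered.

\section{Anosov flows and the figure-eight knot}\label{sec_Anosov}
\subsection{Skew Anosov flows:}\label{skew} Let $\varphi_s$ be a smooth Anosov flow on $M$ with orientable invariant bundles. We denote its lift to $\wM$ by the same symbol. The flow is called \emph{skew} if the leaf space of its weak stable foliation in $\wM$ is a line and the flow is not orbit equivalent to a suspension. Such flows have the following structure.

\begin{thm}[Barbot \cite{Bar}, Fenley \cite{Fen}]\label{strip}
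A skew Anosov flow is transitive, and its stable leaf space can be identified with $\R$ so that the action $\rho_0$ of $\Gamma$ is faithful, minimal and commutes with $x\mapsto x+1$. Moreover:
\begin{enumerate}
\item The space of orbits in $\wM$ is equivariantly homeomorphic to the strip
\[\Orb=\{(x,y)\in\R^2 \ | \ x<y<x+1\}\]
with the diagonal action. The weak stable leaves are the level sets of $x$ and the weak unstable leaves are the level sets of $y$.
\item If $g\neq1$ and $\rho_0(g)$ has a fixed point, then it has exactly two fixed points modulo $\Z$, one attracting and one repelling.
\item If $g\neq 1$ fixes $(x,y)\in\Orb$, then $g$ translates this orbit forwards if $x$ is attracting, and backwards if $x$ is repelling.
\end{enumerate}
\end{thm}

We set
\[\Per=\{g\in\Gamma\setminus\{1\} \ | \ \rho_0(g)\text{ has a fixed point}\}.\]
This set is invariant under conjugation and inversion, and the free homotopy class of each $g\in\Per$ contains a closed orbit. Note that if $g$ translates $(x,y)$ forwards, then the basin of attraction of $x$ is $(y-1,y)$.

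The lifts of a closed orbit form a closed discrete $\Gamma$-orbit $\Pi\subset\Orb$, whose points we write as $p=(x_p,y_p)$. A weak leaf in $\wM$ contains at most one lift of a closed orbit, so distinct points of $\Pi$ differ in both coordinates. A \emph{rectangle} will mean a product $I\times J\subset\Orb$ of non-degenerate compact intervals.

\subsection{Surgeries on the figure-eight knot:} From now on $n\geq5$. The exterior $N$ of the figure-eight knot is the punctured torus bundle with monodromy $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, and
\[\pi_1(N)=\langle a,b,t \ | \ tat^{-1}=aba,\ tbt^{-1}=ba\rangle.\]
Up to orientation $t$ is the meridian $\mu$ and $c=aba^{-1}b^{-1}$ is the longitude $\lambda$. Thus $t$ commutes with $c$, and $\pi_1(M_n)$ is obtained by adding a relation $t^nc^{\pm1}=1$, whose sign will not matter. The conjugates of $t$ generate $\pi_1(M_n)$. The next observation is a special case of results of Ito, Motegi and Teragaito \cite{IMT}.

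\begin{lem}\label{torsion}
In $\pi_1(M_n)$ some product of $n$ conjugates of $t$ is trivial.
\end{lem}
\begin{proof}
The relations give
\begin{align*}
at&=b^{-1}tb, & ba^{-1}b^{-1}t&=btb^{-1},\\
tb&=a^{-1}ta, & ab^{-1}a^{-1}t&=(ab^{-1})\,t\,(ab^{-1})^{-1},
\end{align*}
and $ta$ is conjugate to $at$. Hence both
\[t^2c=(ta)(ba^{-1}b^{-1}t)\quad\text{and}\quad t^2c^{-1}=(tb)(ab^{-1}a^{-1}t)\]
are products of two conjugates of $t$. Now use $t^{n-2}\cdot t^2c^{\pm1}=1$.
\end{proof}

Blowing up the orbit of the origin in the suspension flow of $A$ gives a flow on $N$ transverse to the fibres, whose closed orbits on $\partial N$ are meridians. We orient $\mu$ in the direction of this flow. Following Fried \cite{Fri} one collapses $\partial N$ along a family of circles of slope $-n$ transverse to the flow. The result is a flow on $M_n$ for which the core $K$ of the surgery is a closed orbit, in the class of $t^{\pm1}$. This flow is orbit equivalent to the smooth Anosov flow of Goodman \cite{Goo} (see Shannon \cite{Sha}), its invariant bundles are orientable, and it is skew by Fenley \cite{Fen}. In particular $t\in\Per$, so that $\Per$ generates $\pi_1(M_n)$.

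\begin{thm}[Marty \cite{Mar}]
Every skew Anosov flow is orbit equivalent to an Anosov Reeb flow.
\end{thm}

\noindent We may therefore assume that our flow on $M_n$ is the Reeb flow of a smooth contact form $\alpha_0$. The sign of this form is important, so we check it directly.

\begin{lem}\label{sign}
The contact form $\alpha_0$ is positive on $M_n$.
\end{lem}
\begin{proof}
We compute linking numbers with $K$ in two ways. On the boundary of the surgery torus we have $\mu\cdot\lambda=1$, and $K$ is parallel to $\mu$. The positive meridian of $K$ in $M_n$ is therefore $n\mu-\lambda$, and $\lk(\mu,K)=\frac1n$. Any closed orbit other than $K$ crosses the fibres of $N$ positively, so it is homologous in $N$ to a positive multiple of $\mu$. Hence all these orbits link $K$ positively in $M_n$.

Now orient the manifold by $\alpha_0\wedge d\alpha_0$. It suffices to find one closed orbit that links $K$ positively for this orientation. Let $\omega$ be a closed $1$-form on the complement of $K$ that represents $\lk(\cdot,K)$. We may take it to be $\frac{1}{2\pi}d\vartheta+\mathrm{const}\cdot dz$ in oriented cylindrical coordinates $(r,\vartheta,z)$ around $K$. The Reeb field $X$ is smooth and tangent to $K$, so $\omega(X)$ is bounded. By Stokes' Theorem
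\[\int\omega(X)\,\alpha_0\wedge d\alpha_0=\int\omega\wedge d\alpha_0=\int_K\alpha_0>0.\]
For a transitive Anosov flow every invariant probability measure is a weak limit of measures carried by single closed orbits \cite{Sig}. We apply this to the normalised volume. Since $\omega(X)$ is bounded and continuous away from the null set $K$, its integral over some closed orbit other than $K$ is positive.
\end{proof}

The final ingredient is the case of negative integral slopes in the classification of tight contact structures on these manifolds.

\begin{thm}[Conway--Min \cite{CM}]\label{ConwayMin}
For $n\geq5$ the manifold $M_n$ admits exactly $n-2$ positive tight contact structures up to isotopy, and exactly one of them is universally tight.
\end{thm}

\section{Contact perturbations and branching}\label{sec_perturb}
In this section $\F$ is a taut $C^2$-foliation on $M_n$. We say that $g\in\Gamma$ is \emph{transverse} if there is a positive transversal in $\wM$ from some point $\zeta$ to $g\zeta$. Contact topology enters the proof of Theorem \ref{thmA} through the following proposition.

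\begin{prop}\label{transversals}
Every element of $\Per$ is transverse.
\end{prop}
\begin{proof}
A holonomy invariant transverse measure would define a class in $H^1(M_n,\R)=0$ that is positive on a closed positive transversal through its support. So there is no such measure, and Theorem \ref{Zung} gives a positive non-degenerate contact form $\alpha$ whose Reeb flow is transverse to $\F$. This form is hypertight by Novikov's Theorem. In view of Lemma \ref{sign} both $\ker\alpha$ and $\ker\alpha_0$ are positive and universally tight, so they are isotopic by Theorem \ref{ConwayMin}. After replacing $\alpha$ by $-\alpha$ if necessary the isotopy respects coorientations.

By Theorem \ref{homology} the class of each $g\in\Per$ now contains a closed Reeb orbit of $\alpha$. These orbits are either all positively or all negatively transverse to $\F$. Since $\Per=\Per^{-1}$, the claim follows in both cases.
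\end{proof}

\begin{rem}
For odd $n$ only the count in Theorem \ref{ConwayMin} is needed. Legendrian surgeries on the $(n-4)$-fold stabilisations of the figure-eight knot with $tb=-3$ give $n-3$ tight structures, whose Euler classes $4-n,6-n,\ldots,n-4$ are distinct and non-zero in $\Z/n\Z$. So at most one tight structure has Euler class zero. The Euler class of $\ker\alpha_0$ vanishes since this bundle is a sum of two trivial line bundles. The reduced Heegaard Floer homology of $M_n$ has rank one, and it is non-zero in the spin$^c$-structure of $\F$ by \cite{OS}. This spin$^c$-structure is thus self-conjugate, and the Euler class of $\ker\alpha$ vanishes too.
\end{rem}

We next turn Proposition \ref{transversals} into information about the leaf space. Actions of the fundamental groups of filled punctured torus bundles on leaf spaces were studied by Roberts, Shareshian and Stein \cite{RSS}. In our case the supply of transverse elements allows a short argument.

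\begin{lem}\label{zigzag}
Let $g\in\Gamma$ and let $H,H'$ be half-spaces of opposite signs such that $\overline{gH}\subset H'$ and $\overline{H'}\subset H$. Then $g\notin\Per\cup\{1\}$.
\end{lem}
\begin{proof}
Clearly $g\neq1$. Replacing $(H,H')$ by $(H',gH)$ if necessary, we assume that $H$ is negative. Each of the leaves $\partial H,\partial H'$ then lies on the negative side of the other, so they are incomparable. By (F3) a path from $gH$ to the complement of $H$ has length at least $\epsilon_0$. Hence for $k>j$ a path from $g^kH$ to the complement of $g^jH$ has length at least $(k-j)\epsilon_0$. It follows that the nested sets $g^kH$, $k\in\Z$, have empty intersection and cover $\wM$.

Given $\zeta\in\wM$, there is thus some $k$ with $\zeta\in g^{k-1}H\setminus g^kH$. Any path from $\zeta$ to $g\zeta$ enters the negative half-space $g^kH$, so it is not a positive transversal. By Proposition \ref{transversals} we conclude that $g\notin\Per$.
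\end{proof}

Adapting a term of Caprace and Sageev \cite{CS}, we say that $g$ \emph{flips} a half-space $H$ if $gH\cap H=\emptyset$. In this case $\overline{gH}$ lies in the half-space opposite to $H$, because $g$ preserves the coorientation and so cannot fix $\partial H$. Moreover, both $g$ and $g^{-1}$ flip every half-space contained in $H$.

\begin{lem}\label{flip}
If $\F$ branches upwards, resp.\ downwards, then some element of $\Per$ flips a positive, resp.\ negative half-space.
\end{lem}
\begin{proof}
By symmetry we only treat upward branching, at leaves $L_1,L_2$. The group $\Gamma$ is generated by $\Per$ and does not fix $L_1$ by (F2), so there is a $g\in\Per$ with $gL_1\neq L_1$. If $g$ flips $L_1^+$ we are done. If $g$ flips $L_1^-$, then it flips $L_2^+$ by (\ref{branch}). Otherwise (F1) shows that $\overline{gL_1^+}\subset L_1^+$, after possibly inverting $g$.

The leaves just below $gL_1$ then lie in $L_1^+$, and they are also the leaves just below $gL_2$. Hence $gL_2\subset\overline{L_1^+}$ and $gL_2\neq L_1$. So one of the two half-spaces bounded by $gL_2$ has its closure in $L_1^+$. If this were $gL_2^-$, then by (\ref{branch}) the pair $H=L_1^+$, $H'=gL_2^-$ would contradict Lemma \ref{zigzag}. Thus $gL_2^+\subset L_1^+$, and $g$ flips $L_2^+$.
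\end{proof}

\begin{prop}\label{one_sided}
The foliation $\F$ does not branch both upwards and downwards.
\end{prop}
\begin{proof}
Otherwise Lemma \ref{flip} gives $f,g\in\Per$ and leaves $L,L'$ such that $f$ flips $L^+$ and $g$ flips $L'^-$. By (F2) we may conjugate $g$ so that $L<L'$. Then $g$ and $g^{-1}$ flip $L^-$, and we obtain
\[\overline{fg^{\pm1}L^-}\subset fL^+\quad\text{and}\quad\overline{fL^+}\subset L^-.\]
By Lemma \ref{zigzag} neither $fg$ nor $fg^{-1}$ has a fixed point in the action $\rho_0$. These two maps of $\R$ agree at a fixed point of $g$, so they move all points in the same direction, say to the right. This means that $f(x)>g(x)$ and $f(x)>g^{-1}(x)$ for all $x\in\R$. One of the numbers $g^{\pm1}(x)$ is at least $x$, so $f$ has no fixed point. This contradicts $f\in\Per$.
\end{proof}

\section{Actions on the line}\label{sec_line}
In this section $\Gamma=\pi_1(M_n)$ and $\Pi\subset\Orb$ is the set of lifts of the core $K$. We fix $p_0\in\Pi$ whose stabiliser is generated by $t$. Two points \emph{span} a rectangle if they are opposite corners of it. An ordered pair $(p,q)$ of points of $\Pi$ is an \emph{edge} if it spans a rectangle in $\Orb$ that contains no other point of $\Pi$. The \emph{type} of the edge is the pair of signs of $x_q-x_p$ and $y_q-y_p$. These are the edges of the veering triangulation of Agol and Gu\'eritaud (see \cite{Gue}), and the next lemma reflects the fact that this triangulation of $N$ has only two edges.

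\begin{lem}\label{edges}
The edges of each of the four types form exactly one $\Gamma$-orbit.
\end{lem}
\begin{proof}
Let $Q$ be the orbit space of the flow on the universal cover of $N$, with each boundary line collapsed to a point. Both $\Orb$ and the orbit space $\R^2$ of the suspension of $A$ are quotients of $Q$ by normal subgroups of $\pi_1(N)$. The quotient maps respect the two foliations and their orientations. They are coverings apart from infinite branching over $\Pi$, resp.\ $\Z^2$, and near a branch point each quadrant is mapped bijectively to a quadrant. A rectangle that contains branch values only at its corners therefore lifts to $Q$ and projects to a rectangle of the same kind in the other quotient. So it suffices to prove the claim for pairs of points in $\Z^2$, rectangles with sides parallel to the eigenlines of $A$, and the group $\Z^2\rtimes\langle A\rangle$.

Each open quadrant bounded by the eigenlines contains exactly one vector $e$ among $(\pm1,0),(0,\pm1)$. The pairs $A^ke,A^{k+1}e$ are bases of $\Z^2$, and the cones they span fill the quadrant. Thus each lattice vector in the quadrant has the form $v=iA^ke+jA^{k+1}e$ with integers $i\geq1$ and $j\geq0$. The rectangle spanned by $0$ and $v$ contains $A^ke$, so if $(0,v)$ is an edge then $v=A^ke$. An edge exists in each quadrant, as one sees by minimising the number of lattice points in the rectangle.
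\end{proof}

The following lemma is the point at which we use the shape of the strip $\Orb$.

\begin{lem}\label{chains}
If $p,q\in\Pi$ and $x_p<x_q$, then there is a chain of edges from $p$ to $q$ along which $x$ increases. The same holds with $y$ in place of $x$.
\end{lem}
\begin{proof}
Write $p\prec q$ if such a chain exists. If $p$ and $q$ span a rectangle, then $p\prec q$ by induction on the finite number of points of $\Pi$ in it, since any further point spans smaller rectangles with both $p$ and $q$.

Next suppose that $x_p<x_q<x_p+1$. Choose an edge $(p,p')$ of type $(+,+)$ and an edge $(q,q')$ of type $(-,-)$. As their rectangles lie in $\Orb$, we have
\[x_p<x_{p'}<y_p<y_{p'}<x_p+1,\qquad y_q-1<x_{q'}<x_q<y_{q'}<y_q.\]
Let $t_p,t_q$ be the generators of the stabilisers of $p,q$ for which $x_p$, resp.\ $x_q$ is attracting. Put $p_k=t_p^kp'$ and $q_k=t_q^kq'$. Then $p\prec p_k$ and $q_k\prec q$, and Theorem \ref{strip} gives
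\[p_k\longrightarrow(x_p,x_p+1),\qquad q_k\longrightarrow(x_q,x_q).\]
The other two corners of the rectangle in $\R^2$ spanned by $p_k$ and $q_k$ converge to $(x_p,x_q)$ and $(x_q,x_p+1)$, which both lie in $\Orb$. Since $\Orb$ is open and convex, it contains this rectangle for large $k$. Hence $p\prec p_k\prec q_k\prec q$.

The general case follows by inserting intermediate points, as the numbers $x_p$ are dense in $\R$. For the statement about $y$ we apply the same argument after the change of coordinates $(x,y)\mapsto(y,x+1)$, which preserves $\Orb$ and commutes with $\Gamma$.
\end{proof}

\begin{prop}\label{monotone}
Let $\Gamma$ act on $\Lambda$, where $\Lambda$ is either $\R$ or a leaf space with property (R). Then there is an equivariant map $\Pi\to\Lambda$, $p\mapsto z_p$, such that $z_p$ is a weakly monotone function of $x_p$ or a weakly monotone function of $y_p$. In particular, its image is totally ordered.
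\end{prop}
\begin{proof}
Let $\ell$ be the ray above some point of $\Lambda$. By (R) each element of $\Gamma$ maps a terminal subray of $\ell$ onto a terminal subray of $\ell$. We thus obtain a homomorphism from $\Gamma$ to the group of germs of increasing homeomorphisms at the end of $\ell$. Suppose that $t$ has no fixed point on some terminal subray. Then it moves all points near the end strictly in one direction. The same is true of each conjugate of $t$, with the same direction, and hence of any product of conjugates. This contradicts Lemma \ref{torsion}, so $t$ has fixed points arbitrarily far out on $\ell$.

Let $(p_0,\gamma_1p_0)$ and $(p_0,\gamma_2p_0)$ be edges of types $(+,+)$ and $(+,-)$. Choose a fixed point $z\in\ell$ of $t$ so far out that $\gamma_1z$ and $\gamma_2z$ lie in $\ell$, and set $z_{\gamma p_0}=\gamma z$. This is well defined and equivariant. Assume that $z\leq\gamma_1z$, the other case being the same with all inequalities in $\Lambda$ reversed. If $z\leq\gamma_2z$, then by Lemma \ref{edges} we have $z_p\leq z_q$ for every edge $(p,q)$ with $x_p<x_q$. If $z\geq\gamma_2z$, then $z_p\leq z_q$ for every edge with $y_p<y_q$. In either case Lemma \ref{chains} extends the inequality from edges to all pairs.
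\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Apply Proposition \ref{monotone} to the given action. The group acts on both coordinates of $\Orb$ by $\rho_0$, and we are free to reflect the line, so we may assume that $z_p$ is a non-decreasing function of $x_p$. The orbit $\{z_p\}$ is unbounded in both directions, since a finite supremum or infimum would be a global fixed point. Therefore
\[h(u)=\sup\{x_p \ | \ z_p<u\}\]
is finite for each $u\in\R$. The map $h$ is non-decreasing and equivariant. Its image is invariant under $\rho_0$ and hence dense, so $h$ is continuous and surjective.
\end{proof}

\begin{cor}\label{R_covered}
The leaf space of any taut $C^2$-foliation on $M_n$ is a line.
\end{cor}
\begin{proof}
By Proposition \ref{one_sided} the leaf space has property (R) for one of the two coorientations. So it contains a totally ordered $\Gamma$-orbit by Proposition \ref{monotone}. By (F2) each leaf lies above some point of this orbit. Any two leaves thus have a common lower bound and lie on a common ray. It follows that the leaf space is Hausdorff, and hence a line.
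\end{proof}

\section{Rigidity of Anosov foliations}\label{sec_rigid}
In this section we prove Theorem \ref{thmC}, so $\varphi_s$ is now an arbitrary skew Anosov flow on $M$. As in Ghys' work \cite{Ghy} the aim is to construct an invariant projective structure. We begin with a lemma that concerns only the flow. It says that a transverse rectangle, flowed far into the past, becomes a long thin strip that passes through each stable plaque a bounded number of times.

Let $I\times J\subset\Orb$ be a rectangle. By a \emph{lift} of it we mean a continuous section $D\subset\wM$ over $I\times J$ that is a union of strong unstable segments. A lift can be chosen through any given point over $I\times J$, and its segments have bounded length. Let $C\subset\wM$ be a compact set whose translates cover $\wM$. For $s\geq0$ we consider the finite set
\[\Omega_s=\{\gamma\in\Gamma \ | \ \gamma\varphi_{-s}(D)\cap C\neq\emptyset\}.\]

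\begin{lem}\label{strips}
There are a finite set $S\subset\Gamma$, a compact interval $B$ and a number $m_0$, all independent of $s$, such that the following hold for the action $\rho_0$.
\begin{enumerate}
\item Any two elements of $\Omega_s$ are joined by a sequence of distinct elements $\gamma_i\in\Omega_s$ with $\gamma_{i+1}\gamma_i^{-1}\in S$.
\item The intervals $\gamma I$, $\gamma\in\Omega_s$, lie in $B$, and their maximal length tends to $0$ as $s\to\infty$.
\item Each $x\in\R$ lies in $\gamma I$ for at most $m_0$ elements $\gamma\in\Omega_s$.
\end{enumerate}
Moreover, suppose that $w\in\Per$ has an attracting fixed point with basin $(y-1,y)$, where $y\in J$. If $C$ is sufficiently large, then $\Omega_s$ contains a power $w^{m(s)}$ with $0\leq m(s)\to\infty$.
\end{lem}
\begin{proof}
The connected set $\varphi_{-s}(D)$ is covered by the closed sets $\gamma^{-1}C$, $\gamma\in\Omega_s$, and meets each of them. This gives (1) with $S=\{\sigma \ | \ \sigma C\cap C\neq\emptyset\}$.

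If $\gamma\in\Omega_s$, then $\gamma\varphi_{-s}(D)$ contains a strong unstable segment that meets $C$ and on which $x$ takes precisely the values in $\gamma I$. The length of this segment is bounded, and it tends to $0$ uniformly as $s\to\infty$. So all these segments lie in a fixed compact set $C'$, and (2) follows from the uniform continuity of $x$ on $C'$.

Let $W_x$ be the weak stable leaf with coordinate $x$. We claim that the diameter of $W_x\cap C'$, measured within $W_x$, is bounded independently of $x$. If not, there are convergent sequences $\zeta_k,\zeta_k'$ in $C'$, with $\zeta_k$ and $\zeta_k'$ on the same leaf, whose leafwise distances tend to infinity. Their limits have the same coordinate $x$, so they are joined by a path in a leaf. Since each leaf meets a transversal at most once, lifting this path to nearby leaves yields paths of bounded length from $\zeta_k$ to $\zeta_k'$. This proves the claim.

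The forward flow expands weak stable leaves by at most a bounded factor. Hence the sets $\varphi_s(W_x\cap C')$ have diameter bounded independently of $x$ and $s\geq0$. If $\gamma\in\Omega_s$ and $x\in\gamma I$, then $\gamma\varphi_{-s}(D)$ meets $W_x\cap C'$, so that $\gamma D$ meets $\varphi_s(W_x\cap C')$. As $\Gamma$ acts properly by isometries, the number of such $\gamma$ is uniformly bounded. This proves (3).

Finally, by Theorem \ref{strip} the element $w$ acts as $\varphi_T$, for some $T>0$, on an orbit in the weak unstable leaf with coordinate $y$. Let $\zeta\in D$ lie on this leaf. Its backward orbit stays at a bounded distance from the backward orbit of a point on the invariant orbit. So the points $w^{\lfloor s/T\rfloor}\varphi_{-s}(\zeta)$ remain in a compact set, and it suffices that $C$ contains this set.
\end{proof}

For the rest of the section $\rho$ is an action by $C^2$-diffeomorphisms and $h$ is a semi-conjugacy from $\rho$ to $\rho_0$. We may assume that $h$ is non-decreasing. For a compact interval $I$ we write $\widehat{I}=h^{-1}(I)$, which is again a compact interval. The \emph{distortion} of a diffeomorphism $f$ on an interval is the oscillation of $\log f'$ there. We use Denjoy's estimate: for a composition of maps from a finite set of $C^2$-diffeomorphisms, the distortion is at most a constant times the sum of the lengths of the intermediate images, provided that these lie in a fixed compact set.

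\begin{lem}\label{hyperbolic}
There is a $w\in\Per$ such that $\rho(w)$ has a fixed point $u$ with $\rho(w)'(u)<1$, the point $h(u)$ is attracting for $\rho_0(w)$, and the basin of $u$ is the preimage of the basin of $h(u)$.
\end{lem}
\begin{proof}
This is Sacksteder's argument. Let $x$ be an attracting fixed point of $\rho_0(g)$ for some $g\in\Per$. By minimality its basin contains a point $\gamma x\neq x$. Let $I$ be a compact interval in the basin that contains both points in its interior. For large $k$ the elements $g_1=g^k$ and $g_2=\gamma g^k$ map $I$ to disjoint subintervals of its interior.

The intervals $\rho(g_1^jg_2)\widehat{I}\subset\widehat{I}$, $j\geq0$, are then pairwise disjoint. So the maps $\rho(g_1^jg_2)$ have bounded distortion on $\widehat{I}$, while the lengths of their images tend to $0$. For large $j$ the element $w=g_1^jg_2$ therefore satisfies $\rho(w)'<1$ on $\widehat{I}$, and its iterates shrink $\widehat{I}$ to a fixed point $u$. They also shrink $I$ to the interior point $h(u)$, and the remaining claims follow.
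\end{proof}

If $u$ is a fixed point of a $C^2$-diffeomorphism $f$ with $\kappa=f'(u)<1$, then the iterates $f^m$, $m\geq0$, have uniformly bounded distortion on compact intervals in the basin of $u$. Furthermore, the maps $\kappa^{-m}(f^m-u)$ converge to a $C^1$-diffeomorphism $\psi$ from the basin onto $\R$, which we call the \emph{linearising chart} at $u$.

In \cite{Bow} the next step is carried out by means of Duminy's Theorem. Here it follows directly from Lemma \ref{strips}.

\begin{prop}\label{conjugacy}
The map $h$ is a homeomorphism.
\end{prop}
\begin{proof}
We first claim that for any rectangle $I\times J$, any lift $D$ and sufficiently large $C$, the maps $\rho(\gamma)$ with $\gamma\in\bigcup_s\Omega_s$ have uniformly bounded distortion on $\widehat{I}$. By minimality we may conjugate the element $w$ of Lemma \ref{hyperbolic} so that the basin of $h(u)$ is $(y-1,y)$ with $y\in J$. This basin contains $I$ because $I\times J\subset\Orb$. Hence the maps $\rho(w^{m(s)})$ have bounded distortion on $\widehat{I}$. By parts (2) and (3) of Lemma \ref{strips} we have
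\begin{equation}\label{total}
\sum_{\gamma\in\Omega_s}|\rho(\gamma)\widehat{I}\,|\leq m_0|\widehat{B}|.
\end{equation}
Joining $w^{m(s)}$ to $\gamma$ as in part (1) and applying Denjoy's estimate proves the claim.

Now suppose that $G=h^{-1}(x)$ is a non-degenerate interval, and let $\zeta$ be a point on the weak stable leaf $W_x$. Choose $s_k\to\infty$ and $\gamma_k\in\Gamma$ so that the points $\gamma_k^{-1}\varphi_{s_k}(\zeta)$ converge to a point $\zeta_\infty$, lying over $(x_\infty,y_\infty)$ say. Let $I\times J$ be a rectangle with $(x_\infty,y_\infty)$ in its interior, and let $D$ be a lift through $\zeta_\infty$. After a small change of $s_k$ we have $\gamma_k^{-1}\varphi_{s_k}(\zeta)\in D$ for large $k$. We take $C$ large with $\zeta\in C$, so that $\gamma_k\in\Omega_{s_k}$.

The intervals $\gamma_kI$ contain $x$ and shrink to it. In particular $|\rho(\gamma_k)\widehat{I}\,|\geq|G|$. Let $I'\subset I$ be a non-degenerate compact interval that does not contain $x_\infty$. Since $\gamma_k^{-1}x\to x_\infty$, the intervals $\gamma_kI'$ converge to $x$ and eventually do not contain it. Hence $|\rho(\gamma_k)\widehat{I'}|\to0$, which contradicts the bound on the distortion.
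\end{proof}

From now on we identify the two lines by means of $h$, and we measure lengths in the coordinate in which the action is of class $C^2$. Lemma \ref{strips} remains valid by the uniform continuity of $h^{-1}$ on $B$. For a quadruple $q$ of points $q_1<q_2<q_3<q_4$ we set
\[\CR(q)=\log\frac{(q_3-q_1)(q_4-q_2)}{(q_3-q_2)(q_4-q_1)}.\]

\begin{lem}\label{cross}
Let $f$ be a $C^2$-diffeomorphism of $\R$ and $B$ a compact interval. There is a non-decreasing function $\epsilon$ with $\epsilon(\delta)\to0$ as $\delta\to0$, such that
\[|\CR(fq)-\CR(q)|\leq\delta\,\epsilon(\delta)\]
for all quadruples $q$ in $B$ with $q_4-q_1\leq\delta$.
\end{lem}
\begin{proof}
The function
\[\Delta(u,v)=\log\frac{f(u)-f(v)}{u-v}=\log\int_0^1f'(v+\tau(u-v))\,d\tau\]
is of class $C^1$, and
\[\CR(fq)-\CR(q)=\int_{q_1}^{q_2}\big(\partial_1\Delta(u,q_4)-\partial_1\Delta(u,q_3)\big)\,du.\]
So we can take a modulus of continuity of $\partial_1\Delta$ on $B\times B$.
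\end{proof}

\begin{prop}\label{projective}
The action preserves a real projective structure on $\R$.
\end{prop}
\begin{proof}
Consider the linearising charts at all fixed points of elements of $\Gamma$ where the derivative is less than $1$. This family is non-empty by Lemma \ref{hyperbolic}, and it is $\Gamma$-invariant up to rescaling the charts. By minimality their domains cover $\R$. It remains to show that the transition maps are projective.

Let $\psi_1,\psi_2$ be two such charts, belonging to elements $w_1,w_2$ and defined on the basins $(y_i-1,y_i)$. Let $q$ be a quadruple in the intersection of the basins and put $I=[q_1,q_4]$. There is an interval $J$ containing $y_1$ and $y_2$ such that $I\times J$ is a rectangle in $\Orb$. We apply Lemma \ref{strips} with $C$ so large that $\Omega_s$ contains powers $w_1^{m_1(s)}$ and $w_2^{m_2(s)}$ with $m_i(s)\to\infty$.

Let $\delta_s$ be the maximal length of the intervals $\gamma I$ with $\gamma\in\Omega_s$, and let $\epsilon$ be a function that satisfies Lemma \ref{cross} for all elements of $S$. Summing along a sequence in $\Omega_s$ that joins the two powers, and using (\ref{total}), we obtain
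\[\big|\CR(w_1^{m_1(s)}q)-\CR(w_2^{m_2(s)}q)\big|\leq m_0|B|\,\epsilon(\delta_s)\longrightarrow0.\]
Cross-ratios are invariant under affine maps, so $\CR(w_i^mq)\to\CR(\psi_iq)$ as $m\to\infty$. Thus $\CR(\psi_1q)=\CR(\psi_2q)$ for every $q$, which means that $\psi_2\circ\psi_1^{-1}$ is the restriction of a M\"obius transformation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
The developing map of the projective structure is an increasing local homeomorphism from $\R$ to the universal cover of $\R P^1$, and hence an embedding. The holonomy $\Gamma\to\wPSL$ is injective because $\rho_0$ is faithful.

We claim that its image is discrete. Let $\Pi\subset\Orb$ be the set of lifts of some closed orbit. By minimality there are $p,q\in\Pi$ with $x_p<x_q<y_p$, and by Theorem \ref{strip} only the identity fixes both. If the holonomies of elements $\gamma_k$ converge to the identity, then $\gamma_k$ converges pointwise to the identity on $\R$, and hence on $\Orb$. As $\Pi$ is discrete, $\gamma_k$ fixes $p$ and $q$ for large $k$, which proves the claim.

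The quotient of $\wPSL$ by $\Gamma$ is therefore an aspherical $3$-manifold with the same fundamental group as the closed aspherical manifold $M$. Its third homology is non-zero, so it is closed. Thus $\Gamma$ is a cocompact lattice. Such a quotient is Seifert fibered, so $\Gamma$ has an infinite cyclic normal subgroup and $M$ is not hyperbolic.
\end{proof}

\section{Hyperbolic manifolds without smooth taut foliations}\label{sec_final}
We now return to the manifolds $M_n$ and combine the preceding results.

\begin{cor}\label{no_action}
For $n\geq5$ every homomorphism $\pi_1(M_n)\to\mathrm{Diff}^2_+(\R)$ is trivial.
\end{cor}
\begin{proof}
Otherwise we restrict the action to a component of the complement of its global fixed point set, and obtain a $C^2$-action on a line without global fixed points. It is semi-conjugate to $\rho_0$ by Theorem \ref{thmB}. Since $M_n$ is hyperbolic, this contradicts Theorem \ref{thmC}.
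\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
The Reeb flow of $\alpha_0$ is a smooth volume preserving Anosov flow. By Hurder and Katok \cite{HK} its weak stable foliation is of class $C^{1+\theta}$ for every $\theta<1$. This foliation is cooriented, and it is taut because it has no compact leaves.

Suppose that $\F$ is a coorientable $C^2$-foliation on $M_n$ without Reeb components. Then $\F$ is taut, and by Corollary \ref{R_covered} its leaf space is a line. The transverse coordinates of a foliated atlas give this line a $C^2$-structure, for which $\pi_1(M_n)$ acts by orientation preserving $C^2$-diffeomorphisms. The action is non-trivial by (F2), contradicting Corollary \ref{no_action}. Finally, if $n$ is odd then $H^1(M_n,\Z/2\Z)=0$, so all foliations on $M_n$ are coorientable.
\end{proof}

\begin{rem}
Approximating the weak stable foliation as in \cite{Bow2}, \cite{KR} gives universally tight contact structures of both signs on $M_n$. So for odd $n\geq 5$ these manifolds also show that the existence of such structures does not imply the existence of a \emph{smooth} Reebless foliation, which was asked in the introduction of \cite{Bow}.
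\end{rem}

For even $n$ our argument does not exclude taut $C^2$-foliations that are not coorientable. It also does not classify the taut foliations of low regularity on $M_n$, since Theorem \ref{Zung} requires two derivatives. This is the only use of smoothness in Sections \ref{sec_perturb} and \ref{sec_line}, and it is natural to ask whether the leaf space of every cooriented taut $C^0$-foliation on $M_n$ is a line.

\begin{thebibliography}{99}

\bibitem{BH} E.~Bao and K.~Honda, \emph{Definition of cylindrical contact homology in dimension three}, J. Topol. \textbf{11} (2018).

\bibitem{Bar} T.~Barbot, \emph{Caract\'erisation des flots d'Anosov en dimension 3 par leurs feuilletages faibles}, Ergodic Theory Dynam. Systems \textbf{15} (1995).

\bibitem{BaM} T.~Barthelm\'e and K.~Mann, \emph{Orbit equivalences of $\R$-covered Anosov flows and hyperbolic-like actions on the line}, with an appendix written jointly with J.~Bowden, Geom. Topol. \textbf{28} (2024).

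\bibitem{Bow} J.~Bowden, \emph{Contact structures, deformations and taut foliations}, Geom. Topol. \textbf{20} (2016), arXiv:1304.3833.

\bibitem{Bow2} J.~Bowden, \emph{Approximating $C^0$-foliations by contact structures}, Geom. Funct. Anal. \textbf{26} (2016).

\bibitem{BoM} J.~Bowden and K.~Mann, \emph{$C^0$ stability of boundary actions and inequivalent Anosov flows}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{55} (2022).

\bibitem{BGW} S.~Boyer, C.~McA.~Gordon and L.~Watson, \emph{On L-spaces and left-orderable fundamental groups}, Math. Ann. \textbf{356} (2013).

\bibitem{BNR} M.~Brittenham, R.~Naimi and R.~Roberts, \emph{Graph manifolds and taut foliations}, J. Differential Geom. \textbf{45} (1997).

\bibitem{Cal0} D.~Calegari, \emph{Leafwise smoothing laminations}, Algebr. Geom. Topol. \textbf{1} (2001).

\bibitem{Cal} D.~Calegari, \emph{Foliations and the geometry of 3-manifolds}, Oxford University Press, 2007.

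\bibitem{CS} P.-E.~Caprace and M.~Sageev, \emph{Rank rigidity for CAT(0) cube complexes}, Geom. Funct. Anal. \textbf{21} (2011).

\bibitem{CM} J.~Conway and H.~Min, \emph{Classification of tight contact structures on surgeries on the figure-eight knot}, Geom. Topol. \textbf{24} (2020).

\bibitem{ETh} Y.~Eliashberg and W.~Thurston, \emph{Confoliations}, University Lecture Series \textbf{13}, Amer. Math. Soc., 1998.

\bibitem{Fen} S.~Fenley, \emph{Anosov flows in 3-manifolds}, Ann. of Math. \textbf{139} (1994).

\bibitem{Fri} D.~Fried, \emph{Transitive Anosov flows and pseudo-Anosov maps}, Topology \textbf{22} (1983).

\bibitem{Gab} D.~Gabai, \emph{Foliations and the topology of 3-manifolds}, J. Differential Geom. \textbf{18} (1983).

\bibitem{Ghy} \'E.~Ghys, \emph{Rigidit\'e diff\'erentiable des groupes fuchsiens}, Publ. Math. IH\'ES \textbf{78} (1993).

\bibitem{Goo} S.~Goodman, \emph{Dehn surgery on Anosov flows}, in: Geometric dynamics, Lecture Notes in Math. \textbf{1007}, Springer, 1983.

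\bibitem{Gue} F.~Gu\'eritaud, \emph{Veering triangulations and Cannon--Thurston maps}, J. Topol. \textbf{9} (2016).

\bibitem{Hof} H.~Hofer, \emph{Pseudoholomorphic curves in symplectizations with applications to the Weinstein conjecture in dimension three}, Invent. Math. \textbf{114} (1993).

\bibitem{HK} S.~Hurder and A.~Katok, \emph{Differentiability, rigidity and Godbillon--Vey classes for Anosov flows}, Publ. Math. IH\'ES \textbf{72} (1990).

\bibitem{HN} M.~Hutchings and J.~Nelson, \emph{$S^1$-equivariant contact homology for hypertight contact forms}, J. Topol. \textbf{15} (2022).

\bibitem{IMT} T.~Ito, K.~Motegi and M.~Teragaito, \emph{Generalized torsion and Dehn filling}, Topology Appl. \textbf{301} (2021).

\bibitem{Juh} A.~Juh\'asz, \emph{A survey of Heegaard Floer homology}, in: New ideas in low dimensional topology, World Scientific, 2015.

\bibitem{KR} W.~Kazez and R.~Roberts, \emph{$C^0$ approximations of foliations}, Geom. Topol. \textbf{21} (2017).

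\bibitem{Mar} T.~Marty, \emph{Skewed Anosov flows in dimension 3 are Reeb-like}, J. Eur. Math. Soc. (2025).

\bibitem{Mas} T.~Massoni, \emph{Taut foliations through a contact lens}, arXiv:2608.29989.

\bibitem{OS} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic disks and genus bounds}, Geom. Topol. \textbf{8} (2004).

\bibitem{Rob} R.~Roberts, \emph{Taut foliations in punctured surface bundles, I and II}, Proc. London Math. Soc. \textbf{82} and \textbf{83} (2001).

\bibitem{RSS} R.~Roberts, J.~Shareshian and M.~Stein, \emph{Infinitely many hyperbolic 3-manifolds which contain no Reebless foliation}, J. Amer. Math. Soc. \textbf{16} (2003).

\bibitem{Sha} M.~Shannon, \emph{Dehn surgeries and smooth structures on 3-dimensional transitive Anosov flows}, PhD thesis, Universit\'e de Bourgogne, 2020.

\bibitem{Sig} K.~Sigmund, \emph{On the space of invariant measures for hyperbolic flows}, Amer. J. Math. \textbf{94} (1972).

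\bibitem{Thu} W.~Thurston, \emph{The geometry and topology of three-manifolds}, lecture notes, Princeton University, 1980.

\bibitem{Yu} B.~Yu, \emph{Anosov flows on Dehn surgeries on the figure-eight knot}, Duke Math. J. \textbf{172} (2023).

\bibitem{Zun} J.~Zung, \emph{Reeb flows transverse to foliations}, Geom. Topol. \textbf{28} (2024).

\end{thebibliography}

\end{document}
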